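\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{observation}{Observation}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\net}{\mathcal{N}}
\newcommand{\cc}{\mathrm{cc}}
\newcommand{\rank}{\mathrm{rank}}
\newcommand{\nextv}{\mathrm{next}}

\title{On the Power of Arthur-Merlin Games\\ with Finite-State Verifiers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Two-way probabilistic finite automata can recognize nonregular languages with bounded error, but not in polynomial expected time. More than three decades ago, Dwork and Stockmeyer asked whether this remains true when the automaton is helped by a prover who sees its coins. In this work we show that it does: Arthur-Merlin games with a two-way finite-state verifier and polynomial expected running time define exactly the regular languages. More generally, if a public-coin verifier decides a nonregular language in time $T(n)$ and space $s(n)$, then $2^{O(s(n)+1)}\cdot\log\log T(n)\geq \log n$ for infinitely many $n$. This holds even if a second player argues for rejection.

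In particular, finite-state verifiers need time $2^{n^{\Omega(1)}}$ to decide a nonregular language, and polynomial-time verifiers need space $\Omega(\log\log n)$, in both cases infinitely often. Both bounds are optimal. The proof truncates the data on the boundary between two parts of the input to a small net, in a way that makes no error however often the boundary is crossed.
\end{abstract}

\section{Introduction}
\label{section:Introduction}

The class of regular languages is insensitive to many changes in the definition of a finite automaton. One may add a two-way head or nondeterminism \cite{RabinScott}, or alternation together with a two-way head \cite{LLS}, or bounded-error randomness with a one-way head \cite{Rabin}. In contrast, Freivalds \cite{Freivalds} showed that a two-way probabilistic automaton can recognize $\{0^n1^n\}$ with bounded error. His automaton takes exponential expected time, and this is unavoidable \cite{GreenbergWeiss}. Indeed, Dwork and Stockmeyer \cite{DS90}, and independently Ka\c{n}eps and Freivalds \cite{KanepsFreivalds}, proved that such automata recognize only regular languages in polynomial expected time.

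Dwork and Stockmeyer also studied interactive proofs whose verifier is a two-way probabilistic finite automaton \cite{DS92}. When the coins are public, such a proof system is called an \emph{Arthur-Merlin game}. It can be viewed as an automaton with both random states and existential states, in which the prover, Merlin, makes the existential moves. The game recognizes a language $L$ with error $\epsilon<1/2$ if Merlin can achieve acceptance probability at least $1-\epsilon$ on every word in $L$, and at most $\epsilon$ on every other word. Dwork and Stockmeyer asked whether a game of this kind can recognize a nonregular language in polynomial expected time (see \cite{DS92,CHPW}). Our main result answers this question.

\begin{theorem}[Main Theorem]
\label{theorem:Main}
A language is recognized with bounded error and in polynomial expected time by an Arthur-Merlin game with a two-way finite-state verifier if and only if it is regular.
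\end{theorem}

To the best of our knowledge, the strongest earlier results are due to Condon, Hellerstein, Pottle and Wigderson \cite{CHPW}. They settled the case of a one-way head. For a two-way head, they showed that $L$ is regular provided that \emph{both} $L$ and its complement have polynomial-time games. Their proof uses the matrix whose $(x,y)$ entry tells whether $xy\in L$. A game for $L$ yields a cover of the ones of this matrix by few rectangles, and the game for the complement is needed to cover the zeros. A small cover of the ones does not by itself imply regularity, as the language $\{0^n1^m\mid n\neq m\}$ shows.

Our proof shares the idea of a net on boundary data with the method by which de Oliveira Oliveira \cite{Oliveira} showed that Merlin-Arthur protocols with classical witnesses and quantum verifiers of constant treewidth can be simulated in polynomial time. In that work the verifier is cut along narrow boundaries, each piece is described by the set of tensors that Merlin can induce on its boundary, and the boundary data are truncated to a finite net. We use a net at a cut of the input tape. Rounded boundary probabilities also appear in \cite{DS90,CHPW}. The difference is that we truncate a vector of \emph{values}, and that we do so by a convex map. From a game for $L$ alone, this gives a short deterministic communication protocol for $L$.

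It is natural to ask how much time or space can be granted before nonregular languages appear. We address this question in a more general model, defined formally in Section \ref{section:Preliminaries}. The verifier may have a work tape and real transition probabilities. It may also have universal states, in which the move is made by a second player, the \emph{opponent}.

\begin{definition}
\label{definition:Decides}
Let $T,s:\N\to\N$ be nondecreasing, with $T\geq 4$. A verifier $V$ \emph{decides $L$ in time $T$ and space $s$} if there are constants $0\leq a<b\leq 1$ such that for every word $w$:
\begin{itemize}
\item if $w\in L$, then Merlin has a strategy such that, against every strategy of the opponent, with probability at least $b$ the verifier accepts within $T(|w|)$ steps, using at most $s(|w|)$ work cells;
\item if $w\notin L$, then for every strategy of Merlin, the infimum over the strategies of the opponent of the probability that $V$ ever accepts is at most $a$.
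\end{itemize}
\end{definition}

Note that resources are bounded only for one strategy of Merlin, and only on words in $L$. Other plays need not even halt. This makes the following lower bound stronger.

\begin{theorem}
\label{theorem:Tradeoff}
If a verifier decides a nonregular language in time $T$ and space $s$, then there is a constant $C$ such that, for infinitely many $n$,
\[
C^{\,s(n)+1}\cdot\log\log T(n)\;\geq\;\log n .
\]
\end{theorem}

\begin{corollary}
\label{corollary:Regular}
A language is regular if it is decided
\begin{enumerate}[i.]
\item by a finite-state verifier in time $2^{n^{o(1)}}$, or
\item by a verifier in time $n^{O(1)}$ and space $o(\log\log n)$.
\end{enumerate}
\end{corollary}

The first item extends the time gap of \cite{DS90} from probabilistic automata to games. The second extends Iwama's theorem on alternating space $o(\log\log n)$ \cite{Iwama} to polynomial-time machines that also toss coins. Its space bound is optimal, since deterministic machines recognize nonregular languages in space $O(\log\log n)$ and polynomial time \cite{SHL}. The next theorem states that the time bound in the first item is optimal as well.

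\begin{theorem}
\label{theorem:Tight}
For each integer $d\geq 2$, some nonregular language is decided in time $2^{O(n^{1/d})}$ by a finite-state verifier with fair coins and no universal states.
\end{theorem}

Our method also applies when the time bound is dropped from Definition \ref{definition:Decides}. Let $\cc_L(n)$ be the deterministic communication complexity of deciding whether $xy\in L$, when one party holds $x$, the other holds $y$, and $|x|,|y|\leq n$. It was shown in \cite{DS92} that the palindromes have no finite-state Arthur-Merlin game. The following theorem gives the same conclusion for their complement.

\begin{theorem}
\label{theorem:Unbounded}
If a finite-state verifier decides $L$, with no bound on its running time, then $\cc_L(n)=O(\log n)$. In particular, no finite-state verifier decides the set of binary words that are not palindromes.
\end{theorem}

\subsection{Organization of the Paper}

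Section \ref{section:Preliminaries} fixes our conventions on verifiers and protocols. Sections \ref{section:Interfaces} to \ref{section:Regular} contain the proofs of Theorems \ref{theorem:Main} and \ref{theorem:Tradeoff}, which are outlined below. Theorem \ref{theorem:Tight} is proved in Section \ref{section:Tight} and Theorem \ref{theorem:Unbounded} in Section \ref{section:Unbounded}. Section \ref{section:Conclusion} lists some questions that remain.

\subsection{Sketch of the Proof of Theorem \ref{theorem:Main}}

Cut the input into a prefix $x$ and a suffix $y$. A finite-state verifier can cross the cut in only a constant number $K$ of ways. In Section \ref{section:Interfaces} we record, for each of them, the distributions on the next crossing that Merlin can induce. We call the result a \emph{feasibility interface}. Membership of $xy$ in $L$ is witnessed by a \emph{certificate}: an assignment of real numbers to the crossings whose expectation Merlin can force to increase. Each condition on a certificate depends only on $x$ or only on $y$.

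In \cite{Oliveira}, truncation errors are amplified along a contraction tree, and they are controlled by making the height of the tree logarithmic. In our setting the cut may be crossed $T$ times. A uniform net would therefore need mesh about $1/T$, and would have too many points. In Section \ref{section:Truncation} we instead round the \emph{gaps} between consecutive entries of the certificate to powers of a number $\theta>1$. We shrink lower gaps slightly more than higher ones, so that the rounding is a convex map. By Jensen's inequality, the rounded vector is still a certificate. The resulting net has only $(\log T)^{O(K)}$ points.

In Section \ref{section:Protocol} we show that two parties holding $x$ and $y$ can search this net. They test a central point of the remaining candidates. If it is not a certificate, the name of a violated condition rules out a $1/K$ fraction of the candidates. Hence $O(\log\log T)$ bits suffice, and for polynomial $T$ the matrix of $L$ on words of length at most $n$ has rank $(\log n)^{O(1)}$. By a result of \cite{CHPW}, this rank is $\Omega(n)$ infinitely often unless $L$ is regular (Section \ref{section:Regular}).

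\section{Preliminaries}
\label{section:Preliminaries}

Logarithms are to base $2$ unless another base is shown. For $p,q\in\R^J$ we write $\langle p,q\rangle=\sum_{j\in J}p_jq_j$.

\subsection{Verifiers}

A \emph{verifier} is a Turing machine with a read-only input tape and a one-way infinite work tape. On input $w\in\Sigma^*$ the input tape holds $\vdash w\dashv$. The input head starts on $\vdash$, moves by at most one cell per step in either direction, and never passes the endmarkers. A \emph{finite-state} verifier has no work tape, and we set $s=0$ for it.

There are two halting states, one accepting and one rejecting. Every other state is \emph{existential}, \emph{universal} or \emph{random}. In such a state, the state and the scanned symbols determine a nonempty finite set of moves. In a random state they also determine a probability distribution from which the move is drawn. In an existential state the move is chosen by Merlin, and in a universal state by the opponent. A \emph{strategy} of either player chooses moves as a function of the whole history of the play, including the outcomes of all random moves. The Arthur-Merlin games of Theorem \ref{theorem:Main} are the finite-state verifiers without universal states.

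\subsection{Characteristic Matrices and Protocols}

For $L\subseteq\Sigma^*$, let $M_L(n)$ be the matrix whose rows and columns are indexed by the words of length at most $n$, and whose $(x,y)$ entry is $1$ if $xy\in L$ and $0$ otherwise. In a deterministic protocol for this matrix, Alice holds $x$, Bob holds $y$, and they exchange bits until the transcript determines the entry. Their computational power is unlimited. The least worst-case number of bits is $\cc_L(n)$. The inputs leading to a given transcript form a rectangle, so the matrix is a sum of at most $2^{\cc_L(n)}$ matrices of rank one \cite{MehlhornSchmidt}. Thus, over the reals,
\begin{equation}
\label{equation:LogRank}
\rank\, M_L(n)\leq 2^{\cc_L(n)}.
\end{equation}

\section{Feasibility Interfaces}
\label{section:Interfaces}

The feasibility tensor networks of \cite{Oliveira} attach to each node a set of tensors from which Merlin picks one. In our setting the analogous objects are probability vectors. To make room for the opponent, Merlin picks a set of such vectors, and the opponent picks one of its elements.

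\begin{definition}[Feasibility Interface]
A \emph{feasibility interface} is a pair $(J,\Lambda)$. Here $J$ is a finite set of \emph{nodes} with three distinct elements $o$, $\top$ and $\bot$. The nodes other than $\top$ and $\bot$ are called \emph{inner}. The function $\Lambda$ assigns to each inner node $i$ a family $\Lambda(i)$ of nonempty sets of probability vectors in $\R^J$.
\end{definition}

\begin{definition}[Certificate]
\label{definition:Certificate}
Let $(J,\Lambda)$ be a feasibility interface and let $0\leq a<1$. A vector $q\in\R^J$ \emph{satisfies}
\begin{enumerate}[(i)]
\item the node $\top$ if $q_\bot-q_\top\geq -1$;
\item the node $\bot$ if $q_o-q_\bot>a$;
\item an inner node $i$ if $q_\bot-q_i\geq 0$, or if some $D\in\Lambda(i)$ has $\displaystyle\inf_{p\in D}\sum_{j\in J}p_j(q_j-q_i)>0$.
\end{enumerate}
An \emph{$a$-certificate} is a vector that satisfies every node.
\end{definition}

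The condition at a node $i$ involves only the differences $q_j-q_i$, and it remains true when these differences increase. We record this for later use.

\begin{observation}
\label{observation:Monotone}
Let $i\in J$, and let $u,q\in\R^J$ be such that $u_j-u_i\leq q_j-q_i$ for all $j\in J$. If $u$ satisfies $i$, then so does $q$.
\end{observation}

\subsection{Mapping Verifiers to Feasibility Interfaces}

Until the end of Section \ref{section:Protocol}, we fix a verifier $V$ that decides $L$ in time $T$ and space $s$, with constants $a<b$, and we fix $n\in\N$. Let $V_n$ behave as $V$, except that it rejects instead of using more than $s(2n)$ work cells. A \emph{memory state} of $V_n$ consists of its state, the contents of its work tape and the position of its work head. Let $\Gamma$ be the set of non-halting memory states, and let
\[
J=\{o,\top,\bot\}\cup(\Gamma\times\{\mathrm{left},\mathrm{right}\}),\qquad K=|J|.
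\]
Then $K\leq 2^{O(s(2n)+1)}$.

Let $x$ and $y$ be words of length at most $n$. On input $xy$, the \emph{cut} separates the cells of $\vdash x$ from those of $y\dashv$. We let $o$ stand for the initial configuration. The node $(\mu,\mathrm{left})$ stands for the configuration with memory state $\mu$ and input head immediately to the left of the cut, and $(\mu,\mathrm{right})$ is defined symmetrically. We call $o$ and the nodes $(\mu,\mathrm{left})$ the \emph{left nodes}. The other inner nodes are the \emph{right nodes}.

A \emph{passage} from an inner node $i$ is a play of $V_n$ that starts at $i$ and lasts until the verifier halts or its input head crosses the cut. The \emph{exit} of the passage is $\top$ if the verifier accepts. It is $\bot$ if the verifier rejects or the passage never ends. Otherwise, it is the node reached by crossing the cut. For strategies $\sigma$ of Merlin and $\tau$ of the opponent, let $p(i,\sigma,\tau)\in\R^J$ be the distribution of the exit.

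\begin{definition}[From Verifiers to Feasibility Interfaces]
The interface of the pair $(x,y)$ is $(J,\Lambda_{x,y})$, where $\Lambda_{x,y}(i)$ contains, for each strategy $\sigma$ of Merlin, the set
\[
D(i,\sigma)=\{p(i,\sigma,\tau)\mid \tau\text{ is a strategy of the opponent}\}.
\]
\end{definition}

A passage reads symbols on one side of the cut only. This has the following consequence.

\begin{observation}
\label{observation:Local}
The family $\Lambda_{x,y}(i)$ is independent of $y$ if $i$ is a left node, and independent of $x$ if $i$ is a right node.
\end{observation}

\subsection{Certificates and Membership}

We first show that certificates are sound.

\begin{lemma}
\label{lemma:Soundness}
If $(J,\Lambda_{x,y})$ has an $a$-certificate, then $xy\in L$.
\end{lemma}

\begin{proof}
Let $q$ be an $a$-certificate. After subtracting a constant from all entries, we have $q_\bot=0$, $q_\top\leq 1$ and $q_o>a$. Call an inner node $i$ \emph{active} if $q_i>0$. Since $J$ is finite, there is a $\beta>0$, and a strategy $\sigma_i$ for each active node $i$, such that $\langle p,q\rangle\geq q_i+\beta$ for all $p\in D(i,\sigma_i)$.

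Let Merlin follow $\sigma_i$ during each passage that starts at an active node $i$, and play arbitrarily otherwise. Fix any strategy of the opponent. Let $X_0=o$. If $X_m$ is active, let $X_{m+1}$ be the exit of the passage that starts there. Otherwise, let $X_{m+1}=X_m$. Conditioned on the history up to the start of a passage at an active node $i$, the exit has a distribution in $D(i,\sigma_i)$. Therefore
\[
\E[q_{X_{m+1}}]\;\geq\;\E[q_{X_m}]+\beta\cdot\Pr[X_m\text{ is active}].
\]
These expectations are bounded, so $\Pr[X_m\text{ is active}]$ tends to $0$. Every node other than $\top$ that is not active has a nonpositive entry. Hence
\[
q_o\;\leq\;\E[q_{X_m}]\;\leq\;\Pr[X_m=\top]+\|q\|_\infty\cdot\Pr[X_m\text{ is active}].
\]
Letting $m$ grow, we see that $V_n$ accepts with probability at least $q_o$, whatever the opponent does. Every accepting play of $V_n$ is an accepting play of $V$. Since $q_o>a$, Definition \ref{definition:Decides} implies that $xy\in L$.
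\end{proof}

Conversely, a word in $L$ has a certificate whose inequalities hold with some slack. We obtain it by charging Merlin a small price $\kappa$ for each step he asks for.

\begin{lemma}
\label{lemma:Completeness}
Let $xy\in L$ and $\kappa>0$. There is a vector $v\in[0,1]^J$ with $v_\bot=0$ and $v_o\geq b-\kappa T(2n)$ that has the following property. For each inner node $i$ with $v_i>0$, there is a $D\in\Lambda_{x,y}(i)$ such that $\langle p,v\rangle\geq v_i+\kappa$ for all $p\in D$.
\end{lemma}

\begin{proof}
For $t\in\N$, define a function $P_t$ on the configurations of $V_n$ on $xy$ by backward induction. It equals $1$ on accepting configurations and $0$ on rejecting ones. On the remaining configurations $P_0$ equals $0$, and $P_t$ is the maximum, minimum or expectation of $P_{t-1}$ over the successors, according to whether the state is existential, universal or random. We also set $P_t(\top)=1$ and $P_t(\bot)=0$. By induction, $P_t$ is nondecreasing in $t$. By always choosing a minimizing successor, the opponent holds the probability of acceptance within $t$ steps to at most $P_t(o)$. Thus $P_{T(2n)}(o)\geq b$.

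We claim that for each inner node $i$ and each $t\geq 1$ there is a strategy $\sigma$ such that
\begin{equation}
\label{equation:OnePassage}
\sum_{j\in J}p_j\,P_{t-1}(j)\;\geq\;P_t(i)\qquad\text{for all }p\in D(i,\sigma).
\end{equation}
Let $\sigma$ choose, in step $k\leq t$, a successor that maximizes $P_{t-k}$, and let it play arbitrarily afterwards. Let $Y_k$ be the configuration after $k$ steps, where halting configurations are repeated. Against any opponent, the sequence $P_{t-k}(Y_k)$ for $0\leq k\leq t$ is a submartingale that starts at $P_t(i)$. Stop it at the end of the passage or at time $t$, whichever comes first. If the passage ends at a time $k\leq t$ with exit $j$, then $k\geq1$, and the stopped value is $P_{t-k}(j)\leq P_{t-1}(j)$. Otherwise $Y_t$ is non-halting and the stopped value is $0$. Taking expectations gives (\ref{equation:OnePassage}).

Now define
\[
v_j=\max_{t\in\N}\,\bigl(P_t(j)-\kappa t\bigr)\qquad\text{for }j\in J.
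\]
The maximum is attained and lies in $[0,1]$. Moreover, $v_\bot=0$ and $v_o\geq b-\kappa T(2n)$. If $i$ is an inner node with $v_i>0$, then its maximum is attained at some $t\geq1$. For the strategy $\sigma$ of (\ref{equation:OnePassage}) and every $p\in D(i,\sigma)$,
\[
\langle p,v\rangle\;\geq\;\sum_{j\in J}p_j\bigl(P_{t-1}(j)-\kappa(t-1)\bigr)\;\geq\;P_t(i)-\kappa t+\kappa\;=\;v_i+\kappa.\qedhere
\]
\end{proof}

\section{Truncating Certificates to a Small Net}
\label{section:Truncation}

The goal of this section is to show that certificates can always be taken from one small set, which depends on neither $x$ nor $y$.

\begin{theorem}[Small Net]
\label{theorem:SmallNet}
There is a finite set $\net\subseteq\R^J$ with
\[
\log|\net|=O\bigl(K\cdot(\log K+\log\log T(2n))\bigr)
\]
that contains an $a$-certificate for $(J,\Lambda_{x,y})$ whenever $|x|,|y|\leq n$ and $xy\in L$. The implied constant depends only on $b-a$.
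\end{theorem}

\subsection{Gap Nets}

The \emph{gaps} of a vector are the differences between consecutive elements in the increasing list of its distinct entries.

\begin{definition}[Gap Net]
Let $\eta,\rho\in(0,1)$. Set $\theta=(1-\eta)^{-1/K}$ and $E=K+\lceil\log_\theta(1/\rho)\rceil$. The \emph{gap net} $\net(\eta,\rho)$ is the set of vectors in $\R^J$ whose least entry is $0$ and all of whose gaps belong to $\{1,\theta^{-1},\dots,\theta^{-E}\}$.
\end{definition}

Such a vector is determined by an ordering of $J$ together with $K-1$ consecutive differences, each of which is either $0$ or one of $E+1$ powers of $\theta$. Since $\ln\theta\geq\eta/K$, we obtain the following bound.

\begin{proposition}
\label{proposition:NetSize}
The net $\net(\eta,\rho)$ has at most $(K(E+2))^K$ elements, and $E\leq K+1+(K/\eta)\ln(1/\rho)$.
\end{proposition}

The next lemma is the central step. It says that a vector can be moved onto the net by applying one convex function to all of its entries.

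\begin{lemma}[Convex Truncation]
\label{lemma:Convex}
Let $z\in[0,1]^J$ be a vector whose least entry is $0$ and whose entries are integer multiples of $\rho$. There is a convex, strictly increasing function $\varphi:[0,\infty)\to[0,\infty)$ such that $(\varphi(z_j))_{j\in J}\in\net(\eta,\rho)$ and
\[
(1-\eta)\,\xi\leq\varphi(\xi)\leq\xi\qquad\text{for all }\xi\geq 0.
\]
\end{lemma}

\begin{proof}
Let $0=\xi_0<\xi_1<\dots<\xi_\ell$ be the distinct entries of $z$, so that $\ell<K$. For $1\leq m\leq\ell$, the gap $g_m=\xi_m-\xi_{m-1}$ lies in $[\rho,1]$. Define
\[
h_m=\theta^{\lfloor\log_\theta g_m\rfloor-(\ell-m)}.
\]
The exponent is an integer between $-E$ and $0$, and
\begin{equation}
\label{equation:Slopes}
\theta^{-(\ell-m)-1}\;<\;h_m/g_m\;\leq\;\theta^{-(\ell-m)}.
\end{equation}
Let $\varphi$ be the continuous piecewise linear function with $\varphi(0)=0$ that has slope $h_m/g_m$ on $[\xi_{m-1},\xi_m]$ and slope $1$ on $[\xi_\ell,\infty)$. By (\ref{equation:Slopes}), the slopes are nondecreasing from left to right, and they lie between $\theta^{-K}=1-\eta$ and $1$. Thus $\varphi$ is convex and strictly increasing, and it obeys the stated bounds. The vector $(\varphi(z_j))_{j\in J}$ has least entry $0$ and gaps $h_1,\dots,h_\ell$, so it belongs to $\net(\eta,\rho)$.
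\end{proof}

\subsection{Proof of Theorem \ref{theorem:SmallNet}}

Set
\[
\gamma=b-a,\qquad \eta=\frac{\gamma}{4},\qquad \kappa=\frac{\gamma}{4\,T(2n)},\qquad \rho=\frac{\kappa}{2},
\]
and let $\net=\net(\eta,\rho)$. Proposition \ref{proposition:NetSize} gives $E=O(K\log T(2n))$, and hence the bound on $\log|\net|$.

Suppose that $xy\in L$, and let $v$ be the vector of Lemma \ref{lemma:Completeness}. Let $z_j=\rho\lfloor v_j/\rho\rfloor$, so that $v_j-\rho\leq z_j\leq v_j$ and $z_\bot=0$. Apply Lemma \ref{lemma:Convex} to $z$, and put $u_j=\varphi(z_j)$. Then $u\in\net$. We check that $u$ satisfies every node.

It satisfies $\top$ because $u_\bot=0$ and $u_\top\leq z_\top\leq1$. It satisfies $\bot$ because
\[
u_o\;\geq\;z_o-\eta\;\geq\;b-\kappa T(2n)-\rho-\eta\;\geq\;b-\tfrac58\gamma\;>\;a.
\]
Finally, let $i$ be an inner node. If $z_i=0$, then $u_i=u_\bot$, and $u$ satisfies $i$. Otherwise $v_i>0$, and Lemma \ref{lemma:Completeness} provides a set $D\in\Lambda_{x,y}(i)$ such that, for every $p\in D$,
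\[
\langle p,z\rangle\;\geq\;\langle p,v\rangle-\rho\;\geq\;v_i+\kappa-\rho\;\geq\;z_i+\rho.
\]
By Jensen's inequality and the monotonicity of $\varphi$,
\[
\langle p,u\rangle-u_i\;\geq\;\varphi(\langle p,z\rangle)-\varphi(z_i)\;\geq\;\varphi(z_i+\rho)-\varphi(z_i).
\]
The right-hand side is positive and does not depend on $p$. Hence $u$ satisfies $i$. \qed

\section{Searching the Net with Little Communication}
\label{section:Protocol}

In this section we turn the net of Theorem \ref{theorem:SmallNet} into a deterministic protocol.

\begin{theorem}[Short Protocol]
\label{theorem:Protocol}
We have $\cc_L(n)=O\bigl(K^2\log K\cdot(\log K+\log\log T(2n))\bigr)$. In particular, there is a constant $C_0\geq1$, independent of $n$, such that
\[
\cc_L(n)\leq C_0^{\,s(2n)+1}\cdot\log\log T(2n).
\]
\end{theorem}

For $q\in\R^J$ and $i\in J$, define the \emph{sector}
\[
\mathrm{Sec}(q,i)=\{u\in\R^J\mid u_i-q_i\geq u_j-q_j\text{ for all }j\in J\}.
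\]
By Observation \ref{observation:Monotone}, if $q$ does not satisfy $i$, then $\mathrm{Sec}(q,i)$ contains no certificate. We therefore look for a point $q$ all of whose sectors contain many candidates. Such points are known in tropical convexity (see \cite{ComaneciJoswig}). The idea of testing a balanced point and discarding a cone of candidates was used by Chen, Li and Yannakakis \cite{CLY} to find fixed points of contractions with few queries. We include a proof of the statement that we need.

\begin{lemma}
\label{lemma:Center}
For every nonempty finite set $S\subseteq\R^J$ there is a $q\in\R^J$ such that $|S\cap\mathrm{Sec}(q,i)|\geq|S|/K$ for all $i\in J$.
\end{lemma}

\begin{proof}
Consider the function
\[
\Phi(q)=\frac1{|S|}\sum_{u\in S}\max_{j\in J}\,(u_j-q_j)+\frac1K\sum_{j\in J}q_j.
\]
Replacing each maximum by an average cancels $q$, so $\Phi$ is bounded from below. Since $\Phi$ is a maximum of finitely many affine functions, it attains its minimum at some point $q$. Decrease $q_i$ by a sufficiently small $\delta>0$. The maximum associated with $u$ increases by $\delta$ if $u\in\mathrm{Sec}(q,i)$, and is unchanged otherwise. So $\Phi$ changes by $\delta\cdot(|S\cap\mathrm{Sec}(q,i)|/|S|-1/K)$. By minimality, this quantity is nonnegative.
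\end{proof}

\paragraph{Proof of Theorem \ref{theorem:Protocol}.}
Let $\net$ be the set of Theorem \ref{theorem:SmallNet}. Alice and Bob agree in advance on a point $q(S)$ as in Lemma \ref{lemma:Center} for each nonempty $S\subseteq\net$. They start with $S=\net$ and repeat the following round.
\begin{enumerate}
\item If $S$ is empty, they reject. Otherwise they set $q=q(S)$.
\item Alice names a left node, or one of $\top$ and $\bot$, that $q$ does not satisfy, or says that there is none. Bob does the same for the right nodes.
\item If no node was named, they accept. Otherwise they replace $S$ by $S\setminus\mathrm{Sec}(q,i)$, where $i$ is the first node that was named.
\end{enumerate}
By Observation \ref{observation:Local}, each party can carry out the second step alone. The set $S$ is determined by the transcript, so the point $q$ never has to be sent. A round therefore costs $O(\log K)$ bits. Every round that does not end the protocol multiplies $|S|$ by at most $1-1/K$. Hence there are at most $K\ln|\net|+2$ rounds, which gives the stated cost.

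If the protocol accepts, then $q$ is an $a$-certificate, and $xy\in L$ by Lemma \ref{lemma:Soundness}. Note that this lemma applies to all real vectors, so it does not matter that $q$ may lie outside $\net$. Conversely, if $xy\in L$, then $\net$ contains an $a$-certificate. By Observation \ref{observation:Monotone} this certificate is never removed from $S$. So the protocol cannot reject, and it must accept.

The last assertion of the theorem follows from $K\leq2^{O(s(2n)+1)}$ and $\log\log T(2n)\geq1$. \qed

\section{From Short Protocols to Regular Languages}
\label{section:Regular}

The last ingredient is that nonregular languages have characteristic matrices of large rank. This was proved, with a better constant, by Condon, Hellerstein, Pottle and Wigderson.

\begin{lemma}[\cite{CHPW}]
\label{lemma:Rank}
If $L$ is not regular, then $\rank\, M_L(n)>n/4$ for infinitely many $n$.
\end{lemma}

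For completeness, Subsection \ref{subsection:Rank} contains a short proof of this weaker form. We first derive our main results from it.

\paragraph{Proof of Theorem \ref{theorem:Tradeoff}.}
By Lemma \ref{lemma:Rank}, Inequality (\ref{equation:LogRank}) and Theorem \ref{theorem:Protocol}, infinitely many $n$ satisfy
\[
\log(n/4)\;<\;\cc_L(n)\;\leq\;C_0^{\,s(2n)+1}\cdot\log\log T(2n).
\]
For $n\geq32$ we have $\log(2n)\leq2\log(n/4)$. Thus the theorem holds at the lengths $2n$, with $C=2C_0$. \qed

\medskip
In both cases of Corollary \ref{corollary:Regular}, the quantity $C^{s(n)+1}\log\log T(n)$ is $o(\log n)$ for every constant $C$. The corollary follows.

\paragraph{Proof of Theorem \ref{theorem:Main}.}
Every regular language is recognized by a deterministic automaton in linear time. Conversely, consider a finite-state Arthur-Merlin game that recognizes $L$ with error $\epsilon<1/2$ in expected time at most $t(n)$, where $t$ is a nondecreasing polynomial with $t\geq4$. On a word of length $n$ in $L$, Merlin has a strategy that leads to acceptance with probability at least $1-\epsilon$. By Markov's inequality, the play lasts more than $T(n)=\lceil t(n)/(1/2-\epsilon)\rceil$ steps with probability at most $1/2-\epsilon$. So Definition \ref{definition:Decides} holds with this $T$, and with $s=0$, $a=\epsilon$ and $b=1/2$. By Corollary \ref{corollary:Regular}, $L$ is regular. \qed

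\subsection{Proof of Lemma \ref{lemma:Rank}}
\label{subsection:Rank}

The argument is a linear version of the one used by Karp \cite{Karp} for deterministic automata. Say that $g:\Sigma^*\to\R$ has \emph{dimension at most $e$} if there are a real vector space $W$ of dimension at most $e$, a vector $h\in W$, linear maps $A_c:W\to W$ for $c\in\Sigma$, and a linear functional $\lambda$, such that
\[
g(c_1\cdots c_k)=\lambda(A_{c_k}\cdots A_{c_1}h)
\]
for all words. The spans of the vectors $A_{c_k}\cdots A_{c_1}h$ with $k\leq j$ grow strictly with $j$ until they stabilize. Hence such a function is identically zero if it vanishes on all words of length less than $e$.

Let $f$ be the characteristic function of $L$, and let $r(n)=\rank\, M_L(n)$. Suppose that $r(n)\leq n/4$ for all $n\geq n_0$, where $n_0\geq4$. We will show that $L$ is regular.

Fix $n\geq n_0$. The sequence $r(\lceil n/2\rceil),\dots,r(n)$ is nondecreasing and has more than $n/4+1$ terms, all of which are integers in $[0,n/4]$. So $r(m)=r(m+1)$ for some $m$ with $n/2\leq m<n$. Let $h_x$ be the row of $M_L(m+1)$ indexed by $x$, and let $W$ be the row space of this matrix. The equality of ranks has two consequences. The rows $h_x$ with $|x|\leq m$ span $W$. Also, a vector of $W$ that vanishes on the columns $y$ with $|y|\leq m$ is zero.

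For $c\in\Sigma$, define $A_ch_x=h_{xc}$ for $|x|\leq m$. This extends to a linear map on $W$. Indeed, if $\sum_x\alpha_xh_x=0$, then $\sum_x\alpha_xf(xcy)=0$ for all $|y|\leq m$, and therefore $\sum_x\alpha_xh_{xc}=0$. Let $h$ be the row of the empty word, and let $\lambda$ return the entry in the column of the empty word. These data define a function $f_n$ of dimension at most $n/4$ that agrees with $f$ on all words of length at most $m+1$, and in particular on those of length at most $n/2$.

By taking a direct sum, we see that $f_n-f_{n+1}$ has dimension at most $\lfloor(2n+1)/4\rfloor\leq n/2$. It vanishes on all words of length at most $n/2$, so it is identically zero. Thus all the functions $f_n$ with $n\geq n_0$ coincide, and they must be equal to $f$. It follows that the infinite matrix $(f(xy))_{x,y}$ has finite rank. Each of its rows is then determined by its entries in a fixed finite set of columns. These entries are $0$ or $1$, so there are finitely many distinct rows. By the Myhill-Nerode theorem, $L$ is regular. \qed

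\section{Nonregular Languages vs Verifiers of Subexponential Time}
\label{section:Tight}

In this section we prove Theorem \ref{theorem:Tight}. We use a variant of the equality test of Freivalds \cite{Freivalds}, whose running time is exponential in the numbers being compared. The language is designed so that Merlin can always point to an inequality in which one of the numbers is small.

\paragraph{The language.}
Encode a nonzero vector $c\in\N^d$ by the \emph{record} $R(c)=\#\,\mathtt{1}^{c_1}\mathtt{2}^{c_2}\cdots\mathtt{d}^{c_d}$. Let $h$ be the least index with $c_h>0$, and define
\[
\nextv(c)=
\begin{cases}
(c_h-1,\,0,\dots,0,\,c_{h+1}+1,\,c_{h+2},\dots,c_d)&\text{if }h<d,\\
(c_d+1,\,0,\dots,0)&\text{if }h=d,
\end{cases}
\]
where $c_{h+1}+1$ stands in position $h+1$. This is the usual rule for listing the vectors with a given coordinate sum in colexicographic order. After the last such vector, it passes to the first one with the next sum. Call a word \emph{legal} if it has the form $R(c^1)\cdots R(c^k)$ with $k\geq1$, $c^1=(1,0,\dots,0)$ and $c^{j+1}=\nextv(c^j)$ for all $j<k$. Let $L_d$ be the set of words that are not legal.

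The differences between the lengths of consecutive legal words tend to infinity. By the pumping lemma, the set of legal words is not regular, and so neither is $L_d$. If the last vector of a legal word has coordinate sum $m$, then the word has at least $\binom{m-1+d}{d}\geq m^d/d!$ records. Hence $m=O(n^{1/d})$ if the word has length at most $n$.

\paragraph{The verifier.}
The verifier first checks deterministically that the input is a sequence of records beginning with $R(1,0,\dots,0)$, and accepts if it is not. Merlin then leads the head to two consecutive records $R(c)R(c')$ and names a coordinate $j$. If he fails to do so, the verifier does not accept. Merlin makes no further moves.

The verifier reads the index $h$ from $R(c)$. Given $h$ and $j$, the rule above prescribes for the $j$-th coordinate of $\nextv(c)$ either the constant $0$, or a specific coordinate of $c$ plus one of $-1,0,1$. Call the prescribed number $r$, and let $r'=c'_j$. The verifier repeats the following trial until it halts.
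\begin{itemize}
\item With probability $1/8$, it tosses $12r$ coins and accepts if all show heads.
\item With probability $1/8$, it tosses $12r'$ coins and accepts if all show heads.
\item With probability $3/4$, it tosses $6(r+r')$ coins and rejects if all show heads.
\end{itemize}
A trial needs only finite memory and $O(n)$ steps, since the coins can be tossed while the head sweeps over the two records.

\paragraph{Analysis.}
If the input is legal, then $r=r'$ for every choice of Merlin, and the acceptance probability is at most $1/4$. Now suppose that the input passes the first check but is not legal. Merlin selects the first pair of consecutive records with $c'\neq\nextv(c)$, and a coordinate for which $r\neq r'$. Let $k=\min(r,r')$. A trial accepts with probability at least $2^{-12k}/8$ and rejects with probability at most $(3/4)\cdot2^{-12k-6}$. So the verifier eventually accepts with probability greater than $9/10$.

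The prefix that ends with $R(c)$ is legal, so $k\leq r=O(n^{1/d})$. The expected number of trials is at most $2^{12k+3}$, and the expected time is therefore $2^{O(n^{1/d})}$. By Markov's inequality, the verifier accepts within ten times this bound with probability at least $4/5$. This proves Theorem \ref{theorem:Tight}, with $a=1/4$ and $b=4/5$. \qed

\section{Communication Complexity vs Verifiers of Unbounded Time}
\label{section:Unbounded}

In this section we prove Theorem \ref{theorem:Unbounded}. The first step is the standard observation that exponential time always suffices. We use the following fact: in a finite turn-based stochastic game, the player who wants to reach a target set has an optimal strategy that is deterministic and depends only on the current position \cite{LiggettLippman,Condon}.

\begin{lemma}
\label{lemma:Exponential}
If a finite-state verifier decides $L$ with no time bound, then it decides $L$ in time $2^{O(n)}$.
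\end{lemma}

\begin{proof}
Let $a<b$ be the constants of the verifier, and let $\pi\in(0,1)$ be a lower bound on its positive transition probabilities. On a word of length $n$ in $L$, the verifier has $N=O(n+1)$ configurations. Fix an optimal strategy $\sigma$ of Merlin as above. It achieves acceptance probability at least $b$ against every opponent.

Let $B_0$ be the set of accepting configurations. Obtain $B_{k+1}$ from $B_k$ by adding the existential configurations whose successor under $\sigma$ is in $B_k$, the random configurations that move to $B_k$ with positive probability, and the universal configurations all of whose successors are in $B_k$. The sequence stabilizes at $B=B_N$. From any configuration in $B$, the verifier accepts within $N$ steps with probability at least $\pi^N$, whatever the opponent does. From outside $B$, the opponent can keep the play outside $B$ forever.

Given a strategy $\tau$ of the opponent, let $\tau'$ follow $\tau$ until the play leaves $B$, and keep the play outside $B$ from then on. Against $\tau'$, the verifier accepts with probability at least $b$, and it accepts after more than $mN$ steps with probability at most $(1-\pi^N)^m$. Accepting plays against $\tau'$ never leave $B$, so they have the same probability against $\tau$. Take $m=\lceil\pi^{-N}\ln(2/(b-a))\rceil$. Then, against $\tau$, the verifier accepts within $mN=2^{O(n)}$ steps with probability at least $(a+b)/2$. This constant is greater than $a$, as required.
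\end{proof}

\paragraph{Proof of Theorem \ref{theorem:Unbounded}.}
By Lemma \ref{lemma:Exponential}, Theorem \ref{theorem:Protocol} applies with $s=0$ and $T(n)=2^{O(n)}$. It gives $\cc_L(n)=O(\log n)$. Now let $L$ be the set of binary words that are not palindromes. For $|x|=|y|=n$, we have $xy\notin L$ exactly when $y$ is the reversal of $x$. The corresponding submatrix of $M_L(n)$ is the all-ones matrix minus a permutation matrix, so its rank is at least $2^n-1$. By (\ref{equation:LogRank}), $\cc_L(n)\geq n-1$, and hence no finite-state verifier decides $L$. \qed

\section{Conclusion and Open Problems}
\label{section:Conclusion}

We have shown that a prover who sees the coins adds no power to a two-way probabilistic finite automaton that runs in polynomial expected time. The same holds for two competing players and for any time bound $2^{n^{o(1)}}$. It also holds for polynomial-time verifiers with $o(\log\log n)$ work cells. The main tool was a truncation of boundary values by a convex map, whose loss does not depend on how often the boundary is crossed. There is no analogous statement for quantum verifiers, since two-way automata with a constant number of qubits recognize $\{0^n1^n\}$ in polynomial expected time without any prover \cite{AmbainisWatrous}.

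We leave three questions open. First, for a finite-state verifier with $k$ states that decides a nonregular language, our proof gives $T(n)\geq2^{n^{c}}$ infinitely often, with $c=\Omega(1/(k^2\log k))$. What is the best dependence of $c$ on $k$? Second, the verifier of Theorem \ref{theorem:Tight} is fast when Merlin is honest. Can the same time bound be met against every strategy of Merlin? Finally, the bound of Theorem \ref{theorem:Unbounded} does not distinguish a language from its complement. Is the class of languages that have finite-state Arthur-Merlin games of unbounded running time closed under complementation?

\end{document}
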